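\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theo}[propo]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Brauer characters and eigenvalue multiplicities]{Brauer character bounds and eigenvalue multiplicities in cross-characteristic representations of finite groups of Lie type}
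\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. Let $G$ be a finite quasi-simple group of Lie type and $\vp$ an irreducible Brauer character of $G$ in any characteristic $\ell$ other than the defining one. We prove that
$$|\vp(g)|\leq \vp(1)^{1-c\log|g^G|/\log|G|}$$
for every $\ell'$-element $g$, where $c>0$ is an absolute constant. For ordinary characters this is a theorem of Larsen and Tiep, of which we obtain a new proof. We deduce estimates for the eigenvalue multiplicities of $\ell'$-elements of arbitrary order. In particular, if $G$ has rank $r$ over $\mathbb{F}_q$ and $\vp(1)\geq q^{Cr}$, then all the possible eigenvalues of such an element occur, with nearly equal multiplicities.

\section{Introduction}

Let $G$ be a finite group, $F$ an algebraically closed field of characteristic $\ell\geq 0$, and $V$ an irreducible $FG$-module of dimension $D$. If $g\in G$ has order $d$ modulo $Z(G)$, then $g^d$ acts on $V$ as a scalar $\zeta$, and the eigenvalues of $g$ are among the $d$-th roots of $\zeta$. One would like to know which of these roots occur, and how often. A much studied special case is that of almost cyclic elements. A diagonalizable matrix is almost cyclic when at most one of its eigenvalues is repeated, so reflections and matrices with simple spectrum are examples.

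Such questions arise when a linear group is to be identified from one of its elements, as in \cite{GPPS}. Di Martino and Zalesski \cite{DMZ} set out the programme of finding all finite irreducible linear groups generated by almost cyclic matrices. They classified the semisimple almost cyclic elements of prime-power order in the Weil representations of classical groups, where they expected most examples to lie. Behind this expectation is a more general problem: what does the spectrum of an element look like in an \emph{arbitrary} cross-characteristic representation of a group of Lie type? If $g$ has order prime to $\ell$, its eigenvalue multiplicities carry the same information as the values of the Brauer character of $V$ on the powers of $g$. So the problem is to bound Brauer characters, and this is the subject of the present paper.

We first describe what is known. The work on almost cyclic elements of prime-power order was continued in \cite{DMPZ} for the other cross-characteristic representations, and in \cite{Za} for alternating groups. Minimum polynomials of semisimple elements of prime-power order in classical groups are studied in \cite{TZ}. For $\ell=0$, Katz and Tiep \cite{KT} treat elements with simple spectrum. These results show that eigenvalues occur, or are repeated, but do not give the size of the multiplicities.

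For ordinary characters there is a rich theory of bounds. Gluck \cite{Gl} proved that non-trivial character ratios are $O(q^{-1/2})$. Bounds of the form $\chi(1)^\al$ were found for large classes of elements by Bezrukavnikov, Liebeck, Shalev and Tiep \cite{BLST} and by Guralnick, Larsen and Tiep \cite{GLT}. Finally, Larsen and Tiep \cite[Theorem A]{LT} gave a bound valid for all elements and all characters, and showed that it is optimal up to a constant in the exponent.

Far less is known for Brauer characters. The closest result is \cite[Theorem 1.4]{BLST}. It concerns $GL(n,q)$ and $SL(n,q)$, requires the centralizer of the element to lie in a proper split Levi subgroup, and involves a factor depending on $n$. We know of no earlier bound for the ratios $|\vp(g)|/\vp(1)$, covering all groups of Lie type and all non-central $\ell'$-elements, which even tends to $0$ as $q\to\infty$. The main tools of characteristic zero are not available here. Irreducible Brauer characters are not orthonormal, they do not control products of conjugacy classes, and the decomposition matrices are in general unknown.

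\medskip
Our main result is that the bound of Larsen and Tiep holds in every non-defining characteristic.

\begin{theo}\label{mt1}
There is an absolute constant $c>0$ with the following property. Let $G$ be a finite quasi-simple group of Lie type in characteristic $p$, let $\ell\neq p$, and let $\vp$ be the Brauer character of an irreducible $FG$-module. Then, for every $\ell'$-element $g\in G$,
$$|\vp(g)|\leq \vp(1)^{1-c\frac{\log|g^G|}{\log|G|}}.$$
\end{theo}

This has the following consequences for spectra. No assumption of prime-power order is made.

\begin{theo}\label{mt2}
There are absolute constants $c,C>0$ with the following property. Let $G$ and $\ell$ be as in Theorem $\ref{mt1}$, where $G$ has rank $r$ and field parameter $q$. Let $V$ be an irreducible $FG$-module of dimension $D>1$, with Brauer character $\vp$. Let $g\in G$ be an $\ell'$-element of order $d>1$ modulo $Z(G)$, and let $g^d$ act on $V$ as the scalar $\zeta$. For $\mu\in F$ with $\mu^d=\zeta$, let $D_\mu\geq 0$ be the multiplicity of $\mu$ as an eigenvalue of $g$. Then:

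\medskip
$(1)$ $|\vp(g)|/D\leq (qd)^{-c}$;

\medskip
$(2)$ $|D_\mu/D-1/d|\leq C(qd)^{-c}$;

\medskip
$(3)$ if $D\geq q^{Cr}$, then
$$\Big|D_\mu-\frac{D}{d}\Big|\leq D^{-c/r}\cdot\frac{D}{d}.$$
In particular, in case $(3)$ the minimum polynomial of $g$ on $V$ is $x^d-\zeta$.
\end{theo}

Item (3) is a statement about classical groups of large rank, where $\log_qD$ ranges from the order of $r$ to the order of $r^2$. Its hypothesis is best possible up to the value of $C$. Indeed, for odd $q$ a Singer cycle of $Sp(2r,q)$ has $d=(q^r+1)/2$, and there is a Weil module of dimension $d-1$.

Theorem \ref{mt1} also yields a modular form of the result of \cite{LT} on McKay graphs.

\begin{corol}\label{mt3}
There is an absolute constant $C$ with the following property. Let $G$ be a finite simple group of Lie type in characteristic $p\neq\ell$, and let $V$ be a non-trivial irreducible $FG$-module. If $k\geq C\log|G|/\log\dim V$, then every irreducible $FG$-module is a composition factor of $V^{\otimes k}$.
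\end{corol}

We do not compute the constants. Also, if $\ell$ divides $|g|$, then Theorem \ref{mt2} applies only to the $\ell'$-part of $g$. It then describes the characteristic polynomial of $g$, but not its Jordan blocks.

The proof does not use the ordinary character bounds quoted above. It has two main ingredients. The first is Proposition \ref{mom}, which bounds the moments of a Brauer character on $G$ by its moments on a Sylow $p$-subgroup. Applied to high tensor powers, it replaces the orthogonality relations. The second is Proposition \ref{rank}, which shows that nearly all weights of certain abelian $p$-subgroups on $V$ have rank at least a constant times $(\log_qD)/r$. For complex representations, ranks of weights were studied by Gurevich and Howe \cite{GH} and in \cite{GLT}, and a modular version for symmetric groups appears in \cite{KLT}. The idea of passing from $g$ to random products of conjugates, while keeping track of their support, is used in \cite{LT}. Here the conjugates must stay inside an $\ell'$-subgroup.

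\bigskip
NOTATION

\medskip
Throughout, $\ell\neq p$. If $\ell=0$, then every element is an $\ell'$-element, and Brauer characters are ordinary characters. In arguments involving blocks we replace $\ell=0$ by a prime not dividing $|G|$. The letters $c,C$ denote positive constants, which may change from one occurrence to the next and are absolute unless otherwise stated. We write $\avg$ for the mean over a finite set, $M^H$ for the fixed space of $H$ on a module $M$, and $[g,x]=g^{-1}x^{-1}gx$.

In Sections 2--5, $\bG$ is a simple simply connected algebraic group of rank $r$ in characteristic $p$, with Weyl group $\cW$, and $\si$ is a Steinberg endomorphism such that $G=\bG^\si$ is quasi-simple. The field parameter $q\geq 2$ is the absolute value of the eigenvalues of $\si$ on the character group of a $\si$-stable maximal torus. Thus, for Suzuki and Ree groups, $q^2$ is an odd power of $p$. Apart from finitely many groups, every quasi-simple group of Lie type is a central quotient of such a $G$. For any quasi-simple group of Lie type, $r$ and $q$ are those of its simple quotient.

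We let $\bU$ be the unipotent radical of a $\si$-stable Borel subgroup, and $U=\bU^\si$. Finally, $V$ is an irreducible $FG$-module of dimension $D>1$ with Brauer character $\vp$, and for an $\ell'$-element $g$ we set
$$\rho(g)=|\vp(g)|/D\leq 1.$$

\section{Preliminaries}

We begin with a standard device for positive definite functions, familiar from work on character rigidity such as \cite{Be}. We shall apply it with $H=Q\langle g\rangle$, where $Q$ is a $p$-subgroup normalized by the $\ell'$-element $g$.

\begin{lemma}\label{com}
Let $H$ be an $\ell'$-subgroup of $G$, and let $g\in H$.

$(1)$ If $S\subseteq H$ is a non-empty set of $G$-conjugates of $g$, then $\rho(g)^2\leq\avg_{x,y\in S}\rho(x^{-1}y)$.

$(2)$ If $X$ is a subgroup of $H$, then
$$\rho(g)^2\leq \frac1D\avg_{x\in X}\vp([g,x])\leq\avg_{x\in X}\rho([g,x]).$$
Here $[g,x]$ is uniformly distributed on a set of size $|X:C_X(g)|$.
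\end{lemma}

Proof. As $H$ is an $\ell'$-group, $\vp|_H$ is the character of a complex unitary representation $\pi$. Put $M=\avg_{x\in S}\pi(x)$. By the Cauchy--Schwarz inequality,
$$|\vp(g)|^2=|\tr M|^2\leq D\tr(M^*M)=D\avg_{x,y\in S}\vp(x^{-1}y).$$
This gives (1). For (2), take $S=g^X$ and note that $(g^x)^{-1}g^y$ is conjugate to $[g,yx^{-1}]$. \qed

\medskip
The next lemma collects results from the literature. In it, $C(r)$ depends only on $r$.

\begin{lemma}\label{known}
$(1)$ {\rm (\cite{LS})} We have $D\geq q^{cr}$. If $G$ is classical, with natural module of sufficiently large dimension $n$ over a field $K$, then $D\geq|K|^{n/3}$. For the groups $SL(2,q_1)$, ${}^2B_2(q_1)$ and ${}^2G_2(q_1)$ we have $D\geq cq_1$, $cq_1^{3/2}$ and $cq_1^2$, respectively.

\medskip
$(2)$ {\rm (\cite{GS})} $G$ is generated by at most $C(r)$ conjugates of any non-central element.

\medskip
$(3)$ {\rm (\cite[Theorem D]{LPy}, \cite[Theorems 1 and 2]{Ni})} A quasi-simple group $SL(n,q)$ is a product of $13$ upper and lower unitriangular groups. A unitary, symplectic or spin group of large rank is, modulo its centre, a product of at most $200$ conjugates of the subgroup $SL(W)$ of a Levi subgroup, where $W$ is a maximal totally singular subspace.

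\medskip
$(4)$ {\rm (\cite{LP})} Let $\bQ$ be the unipotent radical of a $\si$-stable parabolic subgroup, and let $Q=\bQ^\si$. If $g\in G$ does not centralize $\bQ$, then $|Q:C_Q(g)|\geq q/C(r)$.
\end{lemma}

Item (4) is a case of the Larsen--Pink inequality \cite[Proposition 3.5 and Theorem 4.2]{LP}. This says that a subvariety of dimension $e$ in a fixed constructible family contains $O(q^e)$ elements of $G$. We apply it to $C_{\bQ}(g)$, noting that $|Q|=q^{\dim\bQ}$.

\medskip
We shall also need two facts about matrices over a finite field $K$.

\begin{lemma}\label{mat}
Let $|K|=q$, and let $j\geq0$ be a real number.

$(1)$ There are at most $q^{2mj}$ matrices of size $m\times m$ and rank at most $j$.

$(2)$ Let $\Lambda$ be chosen uniformly among the $2m\times 2m$ matrices of rank $k$. The probability that a prescribed $m\times m$ submatrix of $\Lambda$ has rank at most $j$ is at most $32q^{2mj-mk/4}$.
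\end{lemma}

Proof. (1) Such a matrix is the product of an $m\times\lfloor j\rfloor$ matrix and a $\lfloor j\rfloor\times m$ matrix.

(2) We can take $\Lambda=PP'$, where $P,P'$ are independent uniform matrices of sizes $2m\times k$ and $k\times 2m$, conditioned to have rank $k$. Each of these two conditions has probability at least $\prod_{i\geq1}(1-2^{-i})>1/4$, so we may drop them at the cost of a factor $16$. The submatrix is then $M=\sum_{i=1}^kx_iy_i$, with independent uniform columns $x_i$ and rows $y_i$ of length $m$.

Let $\omega$ be a non-trivial complex character of $(K,+)$. For any $m\times m$ matrix $\nu$, the mean of $\omega(\tr M\nu)=\prod_i\omega(y_i\nu x_i)$ is $q^{-k\rk\nu}$. By Fourier inversion and (1), the probability that $M$ takes any given value is at most
$$\avg_\nu q^{-k\rk\nu}\leq q^{-mk/4}+q^{-m^2/2}\leq 2q^{-mk/4},$$
as $k\leq 2m$. A second application of (1) gives the result. \qed

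\section{Moments of Brauer characters}

For the Deligne--Lusztig theory used in this section we refer to \cite[Ch. 7]{Ca}. Let $T$ be the group of fixed points of a $\si$-stable maximal torus. For $t\in T$, the group $C_{\bG}(t)$ is connected and reductive. Put $G_t=C_G(t)$, let $U_t$ be a Sylow $p$-subgroup of $G_t$, and let $Q_T^{G_t}$ be the Green function. For a class function $f$ on $G$ define
$$f_T(t)=\frac{|T|}{|G_t|}\sum_{u}Q_T^{G_t}(u)f(tu),$$
where $u$ runs over the unipotent elements of $G_t$. If $t$ is regular, then $f_T(t)=f(t)$. The character formula \cite[Theorem 7.2.8]{Ca} for the Deligne--Lusztig characters $R_T(\theta)$ gives
\begin{equation}\label{adj}
\langle f,R_T(\theta)\rangle_G=\langle f_T,\theta\rangle_T\qquad(\theta\in\Irr T).
\end{equation}
Set $\kappa=(3^r|\cW|)^{1/2}$.

\begin{lemma}\label{green}
For every $t\in T$ we have $|f_T(t)|\leq\kappa\big(\avg_{u\in U_t}|f(tu)|^2\big)^{1/2}$.
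\end{lemma}

Proof. The orthogonality relations for Green functions \cite[Section 7.6]{Ca} give
$$\frac1{|G_t|}\sum_uQ_T^{G_t}(u)^2\leq\frac{|\cW|}{|T|}.$$
Let $T_t$ be a maximally split torus of $G_t$. The unipotent elements of $G_t$ are covered by $|G_t|/(|U_t||T_t|)$ conjugates of $U_t$, so
$$\frac1{|G_t|}\sum_u|f(tu)|^2\leq\frac1{|T_t|}\avg_{u\in U_t}|f(tu)|^2.$$
As $|T|/|T_t|\leq (q+1)^r/(q-1)^r\leq3^r$, the lemma follows from the Cauchy--Schwarz inequality. \qed

\medskip
We regard Brauer characters as class functions on $G$ which vanish outside the set of $\ell'$-elements. If $\Psi$ is a Brauer character, then $\Psi_T$ vanishes outside the subgroup $T'$ of $\ell'$-elements of $T$.

\begin{lemma}\label{blocks}
$(1)$ The restriction of $\vp_T$ to $T'$ is a linear combination of at most $|\cW|$ linear characters.

$(2)$ If $\Psi$ is the Brauer character of an arbitrary $FG$-module, then
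$$\Big|\avg_{t\in T'}\Psi_T(t)\Big|\leq\kappa\Big(\avg_{u\in U}|\Psi(u)|^2\Big)^{1/2}.$$
\end{lemma}

Proof. Let $G^*$ be the dual group. For a semisimple $\ell'$-element $s\in G^*$, let $\mathcal{E}_\ell(G,s)$ be the union of the Lusztig series attached to the semisimple elements with $\ell'$-part $s$. By a theorem of Brou\'e and Michel \cite{BM}, this is a union of $\ell$-blocks. Thus each irreducible Brauer character $\psi$ determines an element $s_\psi$, up to conjugacy.

Identify $\Irr T'$ with the group of characters of $T$ of order prime to $\ell$. Duality gives an isomorphism $\theta\mapsto s_\theta$ from this group to the group of $\ell'$-elements of a maximal torus of $G^*$, and all constituents of $R_T(\theta)$ lie in $\mathcal{E}_\ell(G,s_\theta)$. Now $\psi$ is orthogonal to the ordinary characters outside its block \cite[Ch. 3]{Na}. So, by (\ref{adj}), $\theta$ can occur in $\psi_T|_{T'}$ only if $s_\theta$ is conjugate to $s_\psi$. A semisimple class meets a maximal torus in at most $|\cW|$ elements, and (1) follows.

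For (2), write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ is the sum of the constituents $\psi$ with $s_\psi=1$, counted with multiplicity. By the above, $(\Psi_1)_T$ has mean zero on $T'$, while $(\Psi_0)_T$ is constant on $T'$. So the mean of $\Psi_T$ on $T'$ equals $(\Psi_0)_T(1)$. By Lemma \ref{green}, its absolute value is at most $\kappa\langle\Psi_0,\Psi_0\rangle_U^{1/2}$. The restrictions of $\Psi_0$ and $\Psi_1$ to $U$ are ordinary characters or zero, whence $\langle\Psi_0,\Psi_0\rangle_U\leq\langle\Psi,\Psi\rangle_U$. \qed

\begin{propo}\label{mom}
For every integer $k\geq1$,
$$\frac1{|G|}\sum_{g\in G}|\vp(g)|^{2k}\leq\kappa\Big(\avg_{u\in U}|\vp(u)|^{4k}\Big)^{1/2}.$$
In particular, every $\ell'$-element $g$ satisfies
$$\rho(g)^{2k}\leq\kappa\,|C_G(g)|\Big(\avg_{u\in U}\rho(u)^{4k}\Big)^{1/2}.$$
\end{propo}

Proof. The function $\Psi=|\vp|^{2k}$ is the Brauer character of $(V\otimes V^*)^{\otimes k}$, and the sum to be estimated is $\langle\Psi,1_G\rangle$. By \cite[Corollary 7.6.5]{Ca}, $1_G=\avg_{w\in\cW}R_{T_w}(1)$. For each torus $T$, (\ref{adj}) gives
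$$\langle\Psi,R_T(1)\rangle=\frac{|T'|}{|T|}\avg_{t\in T'}\Psi_T(t).$$
So the first claim follows from Lemma \ref{blocks}(2). For the second, keep only the terms coming from the class of $g$. \qed

\section{Groups of bounded rank}

In this section $r$ is fixed, and $q$ is sufficiently large in terms of $r$. Each occurrence of the letter $\ep$ stands for a quantity $Cq^{-c}$, where $c,C>0$ depend only on $r$. We show that $\rho(g)\leq\ep$ for all non-central $\ell'$-elements $g$. We start with subgroups of rank one.

\begin{lemma}\label{one}
Let $H$ be $SL(2,q_1)$, ${}^2B_2(q_1)$ or ${}^2G_2(q_1)$, where $q_1\geq q$ is a power of $p$, and let $Z$ be the centre of a Sylow $p$-subgroup $P$ of $H$. Let $M$ be an $FH$-module with Brauer character $\vp_M$, and let $1\neq z\in Z$. Then both $\dim M^Z$ and $|\vp_M(z)|$ are at most $\dim M^H+\ep\dim M$.
\end{lemma}

Proof. Let $S$ be a non-trivial irreducible $FH$-module. In the three cases $|P|=q_1,q_1^2,q_1^3$, so $|P|\leq\ep(\dim S)^2$ by Lemma \ref{known}(1).

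On $\ell'$-elements, $\vp_S$ is a sum of boundedly many terms $\pm\chi$ with $\chi\in\Irr H$. For odd $\ell$ this holds because the Sylow $\ell$-subgroups are cyclic and the Brauer trees have at most six edges. For $\ell=2$ it follows from the decomposition matrices in \cite[Ch. 9]{Bo} and \cite{Fo,LM}; the non-principal $2$-blocks of ${}^2G_2(q_1)$ have defect at most $2$. Since $|\chi(z)|^2\leq|C_H(z)|\leq2|P|$, we obtain $|\vp_S(z)|\leq\ep\dim S$. Averaging over $Z$, which has order $q_1$, gives $\dim S^Z\leq\ep\dim S$.

It remains to show that the number $t$ of trivial composition factors of $M$ is at most $\dim M^H+\ep\dim M$. By the long exact sequence, the function $\dim H^0(H,-)-\dim H^1(H,-)$ is superadditive on short exact sequences. As $H$ is perfect, it follows that
$$\dim M^H\geq t-\sum_S\dim H^1(H,S),$$
where $S$ runs over the non-trivial composition factors of $M$.

Let $B=N_H(P)$, and let $I$ be the augmentation submodule of the permutation module on $H/B$, so that $\dim I=|P|$. There is an exact sequence
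$$\Hom_H(I,S)\to H^1(H,S)\to H^1(B,S)=H^1(B/P,S^P).$$
The first term has dimension at most $|P|/\dim S$. As $B/P$ is cyclic, the last has dimension at most $\dim S^P\leq\dim S^Z$. Hence $\dim H^1(H,S)\leq\ep\dim S$, as required. \qed

\begin{lemma}\label{root}
If $1\neq z\in Z(\bU)^\si$, then $\rho(z)\leq\ep$.
\end{lemma}

Proof. Take root subgroups $\bX_\gamma$ with respect to a $\si$-stable maximal torus normalizing $\bU$. Let $\al$ be the highest root and $\beta$ the highest short root. Recall that $Z(\bU)=\bX_\al$, except for types $B_r,C_r,F_4$ with $p=2$ and $G_2$ with $p=3$, where $Z(\bU)=\bX_\al\bX_\beta$. We define subgroups $Z$ and $H$ as follows.

If $G$ is not a Suzuki or Ree group, let $\bX_\gamma$ be a root subgroup in $Z(\bU)$, and put $Z=\bX_\gamma^\si$ and $H=\langle\bX_{\pm\gamma}\rangle^\si\cong SL(2,q)$. Otherwise put $Z=(\bX_\al\bX_\beta)^\si$ and $H=\langle\bX_{\pm\al},\bX_{\pm\beta}\rangle^\si$, which is ${}^2B_2(q^2)$ or ${}^2G_2(q^2)$.

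Let $w_0\in G$ represent the longest element of $\cW$, and let $B=N_G(U)$. In all cases $B$ normalizes $Z$, and both $Z$ and $Z^{w_0}$ are centres of Sylow $p$-subgroups of $H$. By Lemma \ref{one}, $V^Z\cap V^{Z^{w_0}}$ has codimension at most $\ep D$ in each of $V^Z$ and $V^{Z^{w_0}}$.

Let $x\in G$. As $q$ is large, $|Bw_0B|>|G|/2$, so there is $y\in Bw_0B\cap Bw_0Bx$. Both $(Z,Z^y)$ and $(Z^x,Z^y)$ are conjugate to $(Z,Z^{w_0})$. It follows that $V^Z\cap V^{Z^x}$ has codimension at most $\ep D$ in $V^Z$. By Lemma \ref{known}(2), boundedly many conjugates of $Z$ generate $G$. Since $V^G=0$, we conclude that $\dim V^H\leq\dim V^Z\leq\ep D$. Now Lemma \ref{one} gives $\rho(z)\leq\ep$ for $1\neq z\in Z$.

There remains the case where $G$ is untwisted and $z=z_1z_2$, with $1\neq z_1\in\bX_\al^\si$ and $1\neq z_2\in\bX_\beta^\si$. The roots $\al,\beta$ span a subsystem of type $B_2$ or $G_2$, which contains a root $\eta$ orthogonal to $\beta$ and not to $\al$. Conjugating $z$ by the elements $\eta^\vee(a)$, $a\in\mathbb{F}_q^\times$, we get a set $S\subseteq z\bX_\al^\si$ with $|S|\geq(q-1)/3$. By Lemma \ref{com}(1) and the previous paragraph, $\rho(z)^2\leq|S|^{-1}+\ep$. \qed

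\begin{lemma}\label{nonreg}
If $g$ is a non-central $\ell'$-element which is not regular semisimple, then $\rho(g)\leq\ep$.
\end{lemma}

Proof. Suppose first that $g\in U$. We use induction on the least $i$ such that $g$ lies in the $i$-th term $Z_i(\bU)$ of the upper central series. The length of this series is bounded in terms of $r$, and Lemma \ref{root} covers $i=1$. If $i>1$, then $[g,x]\in Z_{i-1}(\bU)$ for all $x\in U$. By Lemma \ref{known}(4), the proportion of $x\in U$ with $[g,x]=1$ is at most $\ep$. So $\rho(g)^2\leq\ep$ by Lemma \ref{com}(2).

In general, $g$ centralizes a non-trivial unipotent element of $G$. By the Borel--Tits theorem, $g$ lies in a proper $\si$-stable parabolic subgroup. Let $Q$ be the group of fixed points of its unipotent radical. If $g$ centralizes $Q$, then $g\in Z(G)Q$ by \cite[Theorem 2.6.5]{GLS}, and the first paragraph applies. Otherwise Lemma \ref{com}(2), Lemma \ref{known}(4) and the first paragraph give $\rho(g)^2\leq\avg_{x\in Q}\rho([g,x])\leq\ep$. \qed

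\begin{propo}\label{bounded}
Every non-central $\ell'$-element $g\in G$ satisfies $\rho(g)\leq\ep$. Hence $\rho(g)\leq D^{-c}$, where $c>0$ depends only on $r$.
\end{propo}

Proof. We may assume that $g$ is regular semisimple. Put $T=C_G(g)$ and $\Psi=|\vp|^2$, and let $t\in T'$. If $t$ is regular, then $|\vp_T(t)|^2=\Psi_T(t)$. If not, then $|U_t|\geq q$, and $\rho(tu)\leq\ep$ for $1\neq u\in U_t$ by Lemma \ref{nonreg}. In this case Lemma \ref{green} gives $|\vp_T(t)|\leq\ep D$ and $|\Psi_T(t)|\leq\ep D^2$. Therefore
$$\avg_{t\in T'}|\vp_T(t)|^2\leq\Big|\avg_{t\in T'}\Psi_T(t)\Big|+\ep D^2.$$
The first term on the right is also at most $\ep D^2$, by Lemmas \ref{blocks}(2) and \ref{nonreg}. By Lemma \ref{blocks}(1), the Cauchy--Schwarz inequality and Parseval's identity,
$$|\vp(g)|^2=|\vp_T(g)|^2\leq|\cW|\avg_{t\in T'}|\vp_T(t)|^2\leq\ep D^2.$$
The last claim holds because $q$ is large and $D\leq|G|\leq q^{C(r)}$. \qed

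\section{Classical groups of large rank}\label{large}

In this section $G$ is $SL(N)$, $SU(N)$, $Sp(N)$ or $Spin(N)$, where $N$ has dimension $n$ over a finite field $K$, and $n$ exceeds a sufficiently large absolute constant. Here we write $q=|K|$; for unitary groups this is the square of the field parameter. In characteristic $2$ we view the groups of type $B_r$ as symplectic groups, so the sesquilinear form on $N$ is non-degenerate unless $G=SL(N)$. We speak of the \emph{linear case} and the \emph{form case} accordingly. The kernel of the action of $G$ on $N$ is a central $p'$-group of order at most $2$, and we identify $p$-subgroups of $G$ with their images.

The \emph{support} of $g\in G$ is
$$s(g)=\min_{\al\in\overline K}\rk(g-\al),$$
the rank being computed on $N\otimes\overline K$. It vanishes only for central elements. If $s(g)<n/2$, then the minimizing $\al$ is unique, and so lies in $K$. As $|G|\leq q^{n^2}$, Lemma \ref{mat}(1) gives, for all real $j\geq0$,
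\begin{equation}\label{count}
|\{g\in G:s(g)\leq j\}|\leq q^{2nj+2}.
\end{equation}
We shall also use the inequalities
\begin{equation}\label{size}
q^{n/3}\leq D\leq q^{n^2},\qquad |U|\geq q^{n^2/4-n}.
\end{equation}
Put $m=\lfloor n/20\rfloor$.

\subsection{A family of abelian subgroups}

An \emph{admissible pair} of size $k\leq n/10$ is a pair $(X,Y)$ of $k$-dimensional spaces of the following kind. In the linear case $X\subset N$, $Y\subset N^*$, and $X$ lies in the annihilator $Y^\perp$ of $Y$. In the form case $X,Y\subset N$, $X\cap Y=0$, and $X\oplus Y$ is totally singular.

Regard $\Hom(N/Y^\perp,X)$ as a subspace of $\End N$. For $\nu$ in this subspace put
$$\tau(\nu)=1+\nu\quad\text{(linear case)},\qquad \tau(\nu)=1+\nu-\nu^*\quad\text{(form case)},$$
where $\nu^*$ is the adjoint of $\nu$. Note that $\nu^*\in\Hom(N/X^\perp,Y)$, so any product of two such maps or their adjoints is zero. It follows that $\tau(\nu)$ preserves the forms on $N$, and that $\tau$ is an isomorphism from the additive group $\Hom(N/Y^\perp,X)$ onto a $p$-subgroup $A(X,Y)$ of $G$. We call $A(X,Y)$ an \emph{admissible subgroup} of size $k$.

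Fix a non-trivial homomorphism $\omega:(K,+)\to F^\times$. The linear characters of $A(X,Y)$ are the maps $\tau(\nu)\mapsto\omega(\tr\Lambda\nu)$, with $\Lambda\in\Hom(X,N/Y^\perp)$. We call $\Lambda$ a \emph{weight}, and write $V=\bigoplus_\Lambda V_\Lambda$ for the decomposition into weight spaces.

The stabilizer of $(X,Y)$ in $G$ induces all of $GL(X)\times GL(N/Y^\perp)$, as there is room to correct the determinant and the spinor norm on a complement. Hence \emph{$\dim V_\Lambda$ depends only on $\rk\Lambda$}. If $X_1\subseteq X$ and $Y_1\subseteq Y$ have equal dimensions, we call $A(X_1,Y_1)$ a \emph{corner} of $A(X,Y)$. In suitable bases, restricting a weight to a corner means taking a submatrix.

\begin{lemma}\label{chain}
There is an absolute constant $h$ with the following property. For every admissible subgroup $A_0$ of size $m$, there are admissible subgroups $A_1,\ldots,A_h$ of size $m$ such that

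$(1)$ $G=Z(G)A_h\cdots A_1A_0$;

$(2)$ for each $i<h$, both $A_i$ and $A_{i+1}$ are corners of an admissible subgroup $B_i$ of size $2m$.
\end{lemma}

Proof. We first show that $G/Z(G)$ is a product of boundedly many admissible subgroups of size $m$. Let $W=N$ in the linear case, and let $W$ be a maximal totally singular subspace otherwise. By Lemma \ref{known}(3), it suffices to cover a unitriangular subgroup of $SL(W)$ by such a product.

Fix the corresponding basis of $W$. For disjoint $m$-subsets $I,J$ of the basis, the block elementary matrices in position $(I,J)$ form an admissible subgroup $A_{IJ}$. Here $X$ is spanned by $I$, and $Y$ by the vectors dual to $J$. Split the basis into at most $21$ intervals of length at most $m$. The unitriangular group is the product of its off-diagonal and diagonal block subgroups. Each off-diagonal one lies in some $A_{IJ}$, and each diagonal one lies in the group $SL(m,q)$ supported on some $m$-subset $I$.

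Every element of $SL(m,q)$ is a commutator $aba^{-1}b^{-1}$ \cite{Th}. In blocks indexed by $I$ and $J$ we have
$$\diag(aba^{-1}b^{-1},1)=\diag(a,a^{-1})\diag(b,b^{-1})\diag((ba)^{-1},ba).$$
By Whitehead's lemma, each factor on the right lies in $(A_{IJ}A_{JI}A_{IJ})^2$. This gives a product as in (1).

Inserting further factors does not affect (1). So it suffices to show that, for admissible pairs $(X_1,Y_1)$ and $(X_2,Y_2)$ of size $m$, there is a third one $(X,Y)$ such that both pairs $(X_i\oplus X,Y_i\oplus Y)$ are admissible. In the form case let $S=X_1+Y_1+X_2+Y_2$. A complement to $S\cap S^\perp$ in $S^\perp$ is non-degenerate of dimension at least $n-8m\geq12m$, and we choose $X\oplus Y$ inside it. In the linear case choose $X\subset(Y_1+Y_2)^\perp$ meeting $X_1+X_2$ trivially. Then choose $Y$ annihilating $X_1+X_2+X$ and meeting $Y_1+Y_2$ trivially. \qed

\medskip
The next result is the main step for large rank. The point is that, if the weights of low rank filled too much of $V$, some vector would generate a proper submodule.

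\begin{propo}\label{rank}
There is an absolute constant $\delta>0$ such that, for every admissible subgroup of size $m$,
$$\sum_{\Lambda:\ q^{m\rk\Lambda}\leq D^\delta}\dim V_\Lambda\leq D^{1-\delta}.$$
\end{propo}

Proof. Let $A_0$ be the given subgroup, and take $h,A_i,B_i$ from Lemma \ref{chain}. Put $\delta=32^{-h}/5$, define the real number $j_0$ by $q^{mj_0}=D^\delta$, and set $j_i=32^ij_0$. Let $V_i$ be the sum of the weight spaces of $A_i$ whose weights have rank at most $j_i$. We have to bound $\dim V_0$.

The space $V_i$ is a sum of weight spaces of $B_i$. Those among them whose weights have rank at most $j_{i+1}$ lie in $V_{i+1}$. Weights of $B_i$ of the same rank have the same multiplicity, so Lemma \ref{mat}(2) bounds the total dimension of the others. We get
\begin{equation}\label{codim}
\dim V_i/(V_i\cap V_{i+1})\leq32q^{2mj_i-mj_{i+1}/4}D=32q^{-6mj_i}D.
\end{equation}

The dimension of the image of $FA_i$ in $\End V_i$ is the number of weights occurring in $V_i$. By Lemma \ref{mat}(1), this image is spanned by the image of a non-empty subset $S_i\subseteq A_i$ with $|S_i|\leq q^{2mj_i}$. Put $P_i=S_i\cdots S_1S_0$. Then
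$$|P_i|\leq q^{2m(j_0+\cdots+j_i)}\leq q^{4mj_i}.$$
Define subspaces $E_0\supseteq E_1\supseteq\cdots\supseteq E_h$ by
$$E_0=V_0,\qquad E_{i+1}=\{v\in E_i:P_iv\subseteq V_{i+1}\}.$$
As $V_i$ is $A_i$-stable, $P_iE_i\subseteq V_i$ for all $i$. So, applying (\ref{codim}) once for each element of $P_i$, we obtain
$$\dim E_i/E_{i+1}\leq32|P_i|q^{-6mj_i}D\leq32q^{-2mj_0}D=32D^{1-2\delta}.$$

Let $v\in E_h$. We claim that $A_i\cdots A_0v$ and $P_iv$ span the same subspace for every $i$. For $i=0$ this is the choice of $S_0$. If it holds for some $i<h$, then this subspace lies in $V_{i+1}$, and the claim for $i+1$ follows from the choice of $S_{i+1}$. By Lemma \ref{chain}(1), the submodule generated by $v$ therefore has dimension at most $|P_h|\leq q^{4mj_h}=D^{4/5}$. As $V$ is irreducible, $v=0$.

Thus $E_h=0$, and $\dim V_0\leq32hD^{1-2\delta}$. For large $n$ this is at most $D^{1-\delta}$, by (\ref{size}). \qed

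\subsection{Elements of small support}

\begin{lemma}\label{fourth}
Let $g$ be an $\ell'$-element with $s=s(g)\leq n/10$. Then $|g^G|\geq q^{ms}$, and there is an admissible subgroup of size $m$ whose weight spaces satisfy
$$\rho(g)^4\leq\frac1D\sum_\Lambda q^{-s\rk\Lambda}\dim V_\Lambda.$$
\end{lemma}

Proof. Choose $\al\in K$ such that $E=\ker(g-\al)$ has codimension $s$. We first construct a $g$-stable decomposition $N=W\oplus N_0\oplus W'$ with $W,W'\subset E$, and an admissible pair $(X,Y)$ of size $m$.

In the linear case take $W,W'$ of dimension $m$ such that $W\oplus W'$ meets $\im(g-\al)$ trivially, and let $N_0$ be a complement containing $\im(g-\al)$. Put $X=W$, and let $Y$ be the annihilator of $W\oplus N_0$.

In the form case $E$ contains a non-degenerate subspace of dimension at least $n-2s$. Hence it contains a non-degenerate subspace $W\oplus W'$, where $W,W'$ are totally singular of dimension $2m$. Put $N_0=(W\oplus W')^\perp$, and write $W=X\oplus Y$.

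In both cases $g=\diag(\al,g_0,\al)$, where $\rk(g_0-\al)=s$. Let $Q$ be the $p$-subgroup of $G$ consisting of the block unitriangular matrices
$$x=\begin{pmatrix}1&\beta_x&*\\0&1&\gamma_x\\0&0&1\end{pmatrix},\qquad \beta_x\in\Hom(N_0,W),\quad\gamma_x\in\Hom(W',N_0).$$
It is normalized by $g$. We extend $\beta_x$ and $\gamma_x$ to $N$ by zero on the other summands. In the linear case $\beta_x$ and $\gamma_x$ are arbitrary, and we define subgroups $Q_1$ and $Q_2$ by the conditions $\gamma_x=0$ and $\beta_x=0$, respectively. In the form case $\beta_x$ is arbitrary and $\gamma_x=-\beta_x^*$. We then define $Q_1$ and $Q_2$ by the conditions $\im\beta_x\subseteq X$ and $\im\beta_x\subseteq Y$, respectively.

In both cases, $x\mapsto\beta_x$ is a homomorphism from $Q_1$ onto $\Hom(N_0,X)$, and $y\mapsto\gamma_y$ is a homomorphism from $Q_2$ onto $\Hom(N/Y^\perp,N_0)$. For $u\in Q_1$ and $y\in Q_2$, matrix multiplication gives
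$$[u,y]=1+\beta_u\gamma_y-\beta_y\gamma_u=\tau(\beta_u\gamma_y).$$
So, for fixed $u$, the element $[u,y]$ is uniformly distributed on the subgroup $\tau(\Hom(N/Y^\perp,\im\beta_u))$ of $A(X,Y)$. A weight $\Lambda$ is trivial on this subgroup precisely when $\Lambda\beta_u=0$. By Lemma \ref{com}(2),
\begin{equation}\label{second}
\rho(u)^2\leq\frac1D\sum_{\Lambda:\ \Lambda\beta_u=0}\dim V_\Lambda.
\end{equation}

Now let $u=[g,x]$, with $x$ uniform in $Q_1$. Then $u\in Q_1$ and $\beta_u=\beta_x(1-\al^{-1}g_0)$. Thus $\beta_u$ is a uniformly distributed linear map from the $s$-dimensional space $N_0/\ker(g_0-\al)$ to $X$. In particular $|g^G|\geq q^{ms}$, and for fixed $\Lambda$ the probability that $\Lambda\beta_u=0$ is $q^{-s\rk\Lambda}$. By Lemma \ref{com}(2) and the Cauchy--Schwarz inequality, $\rho(g)^4\leq\avg_{x\in Q_1}\rho([g,x])^2$. The result now follows from (\ref{second}). \qed

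\begin{corol}\label{small}
If $g$ is an $\ell'$-element with $s=s(g)\leq n/10$, then $\rho(g)\leq D^{-\delta s/(8n)}$.
\end{corol}

Proof. We may assume that $s\geq1$. Put $\xi=D^{-\delta s/(2n)}$, so that $\xi\leq2^{-\delta/6}$ by (\ref{size}). By Lemma \ref{fourth} and Proposition \ref{rank},
$$\rho(g)^4\leq D^{-\delta s/m}+D^{-\delta}\leq\xi^2(1+D^{-\delta/2}).$$
For large $n$ this is at most $\xi$. \qed

\subsection{Elements of large support}

Here we distinguish two cases. Elements of the first kind lie in a suitable parabolic subgroup. Those of the second kind have small centralizers.

\begin{lemma}\label{middle}
Let $g$ be an $\ell'$-element with $s(g)>n/10$. Suppose that $g$ is unipotent, or that $g$ has an eigenspace of dimension greater than $n/20$ on $N\otimes\overline K$. Then $|g^G|\geq q^{n^2/2500}$ and $\rho(g)\leq D^{-c}$.
\end{lemma}

Proof. In this proof, in the linear case, every subspace $W\subseteq N$ counts as totally singular, and $W^\perp$ means $N$. We claim that $g$ stabilizes a totally singular subspace $W$ of some dimension $w$ with $n/200\leq w\leq n/100$.

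This is clear if $g$ is unipotent. Otherwise, let $f$ be the minimum polynomial over $K$ of the eigenvalue in question. Its Galois conjugates have eigenspaces of the same dimension, so $\deg f<20$. Suppose that $W\subseteq\ker f(g)$ is $g$-stable and totally singular, with $\dim W<n/200$. A complement to $W$ in $W^\perp\cap\ker f(g)$ has dimension at least $n/25$. For $v$ in this complement, $W+K[g]v$ is totally singular provided that $v$ is singular and $(g^iv,v)=0$ for $0<i<\deg f$. These conditions are empty in the linear case. Otherwise they amount to at most $40$ homogeneous quadratic equations over $K$, or over its subfield of index $2$ in the unitary case. By the Chevalley--Warning theorem they have a solution $v\neq0$. So we can increase $\dim W$ by a positive amount less than $20$. Starting from $W=0$, we obtain the claim.

Let $Q$ be the unipotent radical of the stabilizer of $W$ in $G$, and put $N_0=W^\perp/W$. There is a $g$-equivariant surjection $Q\to\Hom(N_0,W)$. For each $\al\in\overline K$, the rank of $g-\al$ on $N_0\otimes\overline K$ is at least $s(g)-2w$. Filtering $W\otimes\overline K$ by $g$-stable subspaces with one-dimensional quotients, we see that the maps commuting with $g$ form a subspace of $\Hom(N_0,W)$ of codimension at least
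$$w(s(g)-2w)\geq n^2/2500.$$
Therefore $|g^G|\geq|Q:C_Q(g)|\geq q^{n^2/2500}$.

Every element of $Q$ has support at most $2w\leq n/50$, and so is covered by Corollary \ref{small}. By (\ref{count}), the proportion of $x\in Q$ with $s([g,x])\leq n/20000$ is at most
$$q^{n^2/10000+2-n^2/2500}\leq q^{-n^2/5000}\leq D^{-1/5000}.$$
So Lemma \ref{com}(2) gives $\rho(g)^2\leq D^{-\delta/160000}+D^{-1/5000}$. As $D$ is large, the result follows. \qed

\begin{lemma}\label{top}
Let $g$ be an $\ell'$-element all of whose eigenspaces on $N\otimes\overline K$ have dimension at most $n/20$. Then $|g^G|\geq q^{n^2/10}$ and $\rho(g)\leq D^{-c}$.
\end{lemma}

Proof. The filtration argument just used shows that the centralizer of $g$ in $\End N$ has dimension at most $n^2/20$. So $|C_G(g)|\leq2q^{n^2/20}$, and the first claim follows from (\ref{size}).

By Corollary \ref{small} and Lemma \ref{middle}, there is an absolute constant $b\in(0,1]$ such that $\rho(u)\leq D^{-b}$ for all $u\in U$ with $s(u)>n/100$. By (\ref{count}) and (\ref{size}), the proportion of the remaining elements of $U$ is at most $q^{n^2/50+2-n^2/4+n}\leq q^{-n^2/5}$. Put
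$$k=\Big\lceil\frac{n^2\log q}{b\log D}\Big\rceil\leq\frac{2n^2\log q}{b\log D},$$
where the inequality holds because $D\leq q^{n^2}$. Then
$$\avg_{u\in U}\rho(u)^{4k}\leq D^{-4bk}+q^{-n^2/5}\leq2q^{-n^2/5}.$$
For large $n$ we have $\kappa\leq(6^nn!)^{1/2}\leq q^{n^2/100}$. Proposition \ref{mom} now gives
$$\rho(g)^{2k}\leq q^{n^2/100}\cdot2q^{n^2/20}\cdot\sqrt2\,q^{-n^2/10}\leq q^{-n^2/40}.$$
Hence $\rho(g)\leq q^{-n^2/(80k)}\leq D^{-b/160}$. \qed

\medskip
Lemma \ref{fourth}, Corollary \ref{small} and Lemmas \ref{middle} and \ref{top} cover all $\ell'$-elements. Together with (\ref{count}), they give the following.

\begin{propo}\label{support}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$ and every $\ell'$-element $g\in G$,
$$\rho(g)\leq D^{-c\,s(g)/n}\qquad\text{and}\qquad q^{c\,n\,s(g)}\leq|g^G|\leq q^{4n\,s(g)}.$$
\end{propo}

\section{Proof of Theorems \ref{mt1} and \ref{mt2}}

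Fix $r_0$ such that Proposition \ref{support} applies to all the groups $\bG^\si$ of rank greater than $r_0$.

\medskip
{\bf Proof of Theorem \ref{mt1}}. We may assume that $D=\vp(1)>1$ and that $g$ is not central. Then $g$ is not scalar on $V$, so $\rho(g)<1$. For a fixed group $G$, the primes not dividing $|G|$ all give the same characters as $\ell=0$, so only finitely many pairs $(D,\rho(g))$ arise. Hence any finite set of groups can be accommodated by decreasing $c$.

We may thus assume that $G$ is a central quotient of $\bG^\si$. Lift $g$ to an $\ell'$-element of $\bG^\si$. This does not decrease the size of its class, and $\log|\bG^\si|\leq2\log|G|$. So we may assume that $G=\bG^\si$.

If $r\leq r_0$, then Proposition \ref{bounded} gives $\rho(g)\leq D^{-c}$ for all but finitely many $G$, which suffices. If $r>r_0$, then $\log|g^G|/\log|G|\leq20s(g)/n$ by (\ref{size}) and Proposition \ref{support}. The bound for $\rho(g)$ in that proposition completes the proof. \qed

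\medskip
{\bf Proof of Theorem \ref{mt2}}. Lifting $g$ as above, we may assume that $G=\bG^\si$, or that $G$ belongs to a fixed finite set of groups. Let $x\in G$ be an $\ell'$-element of order $e>1$ modulo $Z(G)$. We claim that
\begin{equation}\label{class}
|x^G|\geq(qe)^{cr}.
\end{equation}
This is trivial for a finite set of groups, so let $G=\bG^\si$. If $r\leq r_0$, then $qe\leq q^C$. Also $|x^G|\geq q^c$ by Lemma \ref{known}(1), since the complex permutation module on $x^G$ has a non-trivial constituent. If $r>r_0$, the minimum polynomial of $x$ on $N$ has degree at most $s(x)+1$. Hence $e\leq|K|^{s(x)+1}$, and $qe\leq|K|^{3s(x)}$. So (\ref{class}) follows from Proposition \ref{support}.

Since $\log|G|\leq Cr^2\log q$, Theorem \ref{mt1} and (\ref{class}) give an absolute constant $c_1>0$ such that
$$\rho(x)\leq(qe)^{-\lambda},\qquad\text{where }\lambda=\frac{c_1\log D}{r\log q}.$$
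By Lemma \ref{known}(1), $\lambda\geq c_2$ for an absolute constant $c_2\in(0,1]$. This proves (1).

Let $\hat\mu$ be the complex root of unity corresponding to $\mu$. Then
$$D_\mu=\frac1d\sum_{i=0}^{d-1}\hat\mu^{-i}\vp(g^i).$$
For each divisor $e$ of $d$, at most $e$ of the elements $g^i$ in this sum have order $e$ modulo $Z(G)$. Therefore
\begin{equation}\label{fourier}
\Big|\frac{dD_\mu}{D}-1\Big|\leq q^{-\lambda}\sum_{e\mid d,\ e>1}e^{1-\lambda}.
\end{equation}
The number of divisors of $d$ is at most $Cd^{c_2/2}$, so the right side is at most $Cq^{-c_2}d^{1-c_2/2}$. Dividing by $d$ gives (2).

Finally, if $D\geq q^{3r/c_1}$, then $\lambda\geq3$. The sum in (\ref{fourier}) is then less than $1$, while $q^{-\lambda}=D^{-c_1/r}$. This proves the inequality in (3). It shows that $D_\mu>0$ for every $\mu$, so the minimum polynomial of $g$ is $x^d-\zeta$. \qed

\medskip
{\bf Proof of Corollary \ref{mt3}}. Let $\Phi$ be the character of the projective cover of an irreducible module $S$. The multiplicity of $S$ as a composition factor of $V^{\otimes k}$ is
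$$\langle\vp^k,\Phi\rangle\geq\frac{D^k\Phi(1)}{|G|}\Big(1-\sum_{g\neq1}\rho(g)^k\Big),$$
the sum being over $\ell'$-elements. It suffices to show that this sum is less than $1$.

If $r\leq r_0$, the proof of Theorem \ref{mt1} gives $\rho(g)\leq D^{-c}$ for $g\neq1$, so the sum is at most $|G|D^{-ck}$. If $r>r_0$, lift the elements to $\bG^\si$. By (\ref{count}) and Proposition \ref{support}, the sum is at most
$$\sum_{s\geq1}\big(|K|^{4n}D^{-ck/n}\big)^s,$$
which is less than $1$ once $D^{ck}\geq|K|^{5n^2}$. In both cases the condition $k\geq C\log|G|/\log D$ is sufficient. \qed

\end{document}
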